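\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{i}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
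\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Lh}{\widehat{L}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\Lah}{\widehat{\Lambda}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\ddz}{\frac{d}{dz}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Vect}{Vect}

\begin{document}

\title[Almost-graded Lie algebras of finite type]
{Simple almost-graded Lie algebras of finite type are Krichever-Novikov algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Punctured compact Riemann surfaces give rise to almost-graded Lie algebras, the algebras of Krichever-Novikov type. We prove a converse. Call an almost-grading of finite type if it has linear growth and its positive and negative parts are finitely generated. An infinite dimensional simple complex Lie algebra admits an almost-grading of finite type if and only if it is the algebra of vector fields on a smooth affine curve. The almost-grading then determines a splitting of the punctures into in-points and out-points. More generally, a non-zero almost-graded Lie algebra of finite type either has a proper subalgebra of finite codimension containing all components of large degree, or has a quotient which agrees up to finite dimensions with a vector field algebra or a (possibly twisted) current algebra of a curve. This is an almost-graded counterpart of the classification of Kac and Mathieu in linear growth. The discrete list of the graded case is replaced by the moduli spaces of punctured curves.
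\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Almost-graded Lie algebras entered mathematics through geometry. The Witt algebra and the current algebras $\g\otimes\C[z^{-1},z]$ owe their grading to the action of $\C^*$ on the twice punctured sphere. In higher genus there is no such action. Krichever and Novikov \cite{KN} found that the algebras of meromorphic vector fields and currents with two poles still decompose as $L=\bigoplus_n L_n$, in such a way that $[L_n,L_m]$ only involves degrees at bounded distance from $n+m$. Schlichenmaier extended this to any number of poles. The weaker structure suffices for highest weight modules, semi-infinite wedge forms and the Sugawara construction, and it underlies the global operator approach to conformal field theory, see \cite{Sch}.

The same algebras appear in deformation theory. Fialowski and Schlichenmaier \cite{FS1,FS2,FS3} showed that the Witt algebra and the current algebras, although formally rigid, lie in non-trivial families of almost-graded algebras. Their families come from families of curves, and they raise the problem of finding a moduli space for such structures. Any solution depends on the following question. Do simple almost-graded Lie algebras necessarily come from curves, or are the algebras of Krichever-Novikov type only one class of examples among others?

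For graded algebras the answer is classical. Kac \cite{Kac1} conjectured the list of graded simple Lie algebras of polynomial growth and proved it under additional hypotheses. Mathieu proved it for linear growth \cite{M1} and then in general \cite{M2}. To our knowledge there has been no corresponding result for almost-graded algebras. The known structure theorems start from a curve. The vector field algebra is simple and determines the curve \cite{Gra,Sie}, and families of curves give families of algebras \cite{Wag}. Recently Mathieu \cite{M3} showed that all subalgebras of a vector field algebra are finitely generated, and Buzaglo and Ingalls \cite{BI} showed that the infinite dimensional ones are again vector field algebras up to finite codimension.

\medskip

In this article we construct the curve from the abstract algebra. We call an almost-grading \emph{of finite type} if it has linear growth and the subalgebras $L_+$ and $L_-$, spanned by the components of large positive and of large negative degree, are finitely generated. Our main results are Theorems \ref{T:simple} and \ref{T:main}. The first one says:

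\smallskip
\emph{An infinite dimensional simple Lie algebra admits an almost-grading of finite type if and only if it is the algebra of vector fields on a smooth affine curve.}
\smallskip

\noindent
The second one does not assume simplicity, and it accounts for the current algebras as well. It follows that the infinite dimensional simple almost-graded algebras of finite type are parameterized by the moduli spaces of punctured curves, and that no deformation, over whatever base, can produce a new one.

One might try to pass to the associated graded algebra and quote Mathieu's theorem. This fails, because nothing is assumed about the leading terms of the bracket. After a shift of all degrees by a constant the associated graded algebra is even abelian. Root systems are not available either, as in positive genus the vector field algebra has no non-zero $\ad$-diagonalizable element. Our main task is therefore to find, by algebraic means, one puncture of the future curve and the correct filtration at this puncture. Only then does the graded classification apply. We use that classification as a tool and do not reprove it. Whether the finite generation of $L_\pm$ is automatic for simple algebras remains open.

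\medskip

The article is organized as follows. Section \ref{S:gen} fixes the notation and recalls the results on filtered and graded algebras which we need. In Section \ref{S:kn} we describe the geometric examples and state the classification.

\medskip

In Section \ref{S:unip} we enlarge $L_+$ to a subalgebra $Z$ which acts unipotently on $L/Z$ and has two extremal properties. The process is controlled by the codimension of $Z+L_-$, which plays the role of the genus.

\medskip

In Section \ref{S:point} we choose a minimal infinite dimensional submodule of $L/Z$. It is the substitute for the space of polar parts at one puncture. The key step is that all of $L$ preserves this submodule up to finite dimensions. This rests on a counting argument in the spirit of Bernstein's inequality.

\medskip

In Section \ref{S:local} we identify the local algebra at the puncture. It is $\C((z))\ddz$ or a completed loop algebra. Section \ref{S:curve} recovers the curve and finishes the proofs. Section \ref{S:moduli} gives the consequences for moduli and deformations. Two calculations with loop algebras are postponed to an appendix.

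\section{Some generalities on almost-graded Lie algebras}\label{S:gen}

\subsection{Almost-gradings}
All algebras are defined over $\C$. An \emph{almost-grading} of a Lie algebra $L$ is a decomposition $L=\bigoplus_{n\in\Z}L_n$ into finite-dimensional subspaces, together with an integer $R\ge0$, such that
\begin{equation}\label{E:alm}
[L_n,L_m]\subseteq L_{[n+m-R,\,n+m+R]},\qquad n,m\in\Z .
\end{equation}
Here $L_{[a,b]}=\bigoplus_{a\le n\le b}L_n$, and $L_{\ge n}$, $L_{\le n}$ are defined in the same way. We set $L_+=L_{\ge R+1}$ and $L_-=L_{\le -R-1}$. Then
\begin{equation}\label{E:shift}
[L_+,L_{\ge n}]\subseteq L_{\ge n+1},\qquad [L_-,L_{\le n}]\subseteq L_{\le n-1}.
\end{equation}
In particular $L_+$ and $L_-$ are subalgebras.

\begin{definition}\label{D:ft}
(a) The almost-grading is \emph{of finite type} if $\dim L_{[-k,k]}=O(k)$ and the Lie algebras $L_+$ and $L_-$ are finitely generated.
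\newline
(b) It is \emph{polar} if no proper subalgebra of finite codimension contains one of the spaces $L_{\ge n}$.
\end{definition}

The growth condition holds if the $\dim L_n$ are bounded. Condition (b) expresses that poles of all orders are allowed at the in-points. It holds if $L=[L_{\ge n},L]$ for all $n$. Indeed, a subalgebra of finite codimension which contains $L_{\ge n}$ contains $[L_{\ge m},L]$ for large $m$.

Let $L'$ be the space of linear forms on $L$ which vanish on all but finitely many $L_n$. It is an $L$-module via $(x\xi)(y)=-\xi([x,y])$. For $X\subseteq L$ we write $X^\perp$ for the annihilator in $L'$, and for $X\subseteq L'$ we write $X^\perp$ for the annihilator in $L$. An algebra of finite type is finitely generated, and \eqref{E:alm} gives the following property, to which we refer as \emph{linear growth}. The words of length at most $k$ in finitely many elements of $L$, applied to finitely many vectors of $L$ or $L'$, span a space of dimension $O(k)$.

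Two subspaces are \emph{commensurable} if their intersection has finite codimension in both. An infinite dimensional Lie algebra is \emph{just infinite} if all its non-zero ideals have finite codimension. A module over a Lie algebra $Z$ is \emph{unipotent} if it is a union of finite-dimensional submodules on which $Z$ acts by nilpotent operators. The \emph{height} of a vector $y$ is then the least $k$ such that all products of $k$ elements of $Z$ annihilate $y$.

\subsection{The filtration defined by a subalgebra}\label{SS:weis}
Let $P$ be a subalgebra of a Lie algebra and $V=P+F$ a $P$-submodule, with $\dim F<\infty$. Following Weisfeiler \cite{Wei} we set $P_0=P$, $P_{-1}=V$ and
\[
P_{-k-1}=P_{-k}+[F,P_{-k}]\quad(k\ge1),\qquad
P_{k+1}=\{x\in P_k\mid [F,x]\subseteq P_k\}\quad(k\ge0).
\]
Then $[P_i,P_j]\subseteq P_{i+j}$. The union of the $P_k$ is the subalgebra generated by $V$, and their intersection is an ideal of this subalgebra. The graded algebra $G=\bigoplus_k P_k/P_{k+1}$ has finite-dimensional components, and $G_{-1}$ generates its negative part. It is \emph{transitive}, i.e. $[G_{-1},x]\ne0$ for $0\ne x\in G_k$, $k\ge0$.

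For the elementary properties of linearly compact vector spaces we refer to \cite{Gui1}. In such a space a decreasing sequence of non-empty closed affine subspaces has non-empty intersection, and a decreasing sequence of open subspaces with zero intersection is a base of neighbourhoods of $0$.

\subsection{Graded simple Lie algebras}
By a \emph{loop algebra} we mean the derived algebra of a twisted or untwisted affine Kac-Moody algebra, divided by its centre.

\begin{theorem}[Mathieu \cite{M1,M2}]\label{T:mathieu}
Let $G$ be an infinite dimensional $\Z$-graded Lie algebra with $\sum_{|n|\le k}\dim G_n=O(k)$ which has no non-zero proper graded ideal. Then $G$ is isomorphic to $\C[z]\ddz$, to the Witt algebra $\C[z^{-1},z]\ddz$, or to a loop algebra.
\end{theorem}

In the first two cases the grading is a multiple of the standard one, up to an automorphism. In the third case there are homogeneous Chevalley generators with $\deg e_i=-\deg f_i\ge0$, see \cite[Thm.~8.5]{Kac2}. The centroid of a loop algebra $\fs$ is $\C[t^{-1},t]$ with $\deg t>0$. The \emph{completed loop algebra} $\fs\otimes_{\C[t^{-1},t]}\C((t))$ is a finite-dimensional central simple Lie algebra over $\C((t))$.

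\section{Krichever-Novikov algebras}\label{S:kn}

\subsection{The geometric examples}
Let $X$ be a smooth irreducible affine curve, i.e. a compact Riemann surface with a non-empty finite set of punctures removed. We write $\C[X]$ for its coordinate algebra, $\C(X)$ for its function field, and $\Vect(X)=\Der\C[X]$ for its vector field algebra.

Suppose that the punctures are split into non-empty sets $I$ and $O$, the in-points and the out-points. Then $\Vect(X)$, $\C[X]$ and the current algebras $\g\otimes\C[X]$ carry almost-gradings with components of bounded dimension, see \cite{KN} and \cite[Ch.~3,~4]{Sch}. The spaces $L_{\ge n}$ are given by lower bounds for the orders at $I$. The space $L_+$ (resp. $L_-$) is commensurable with the space of elements having poles only in $O$ (resp. $I$).

\begin{proposition}\label{P:examples}
(a) The algebra $\Vect(X)$ is simple and admits an almost-grading of finite type.
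\newline
(b) For a finite-dimensional simple $\g$ the algebra $\g\otimes\C[X]$ is just infinite. Its almost-grading defined by $I$ and $O$ is polar and of finite type.
\end{proposition}

\begin{proof}
(a) For the simplicity see \cite{Gra,Sie}. If there is only one puncture, remove a second point and take it as the in-point. Then $\Vect(X)$ is the part $L_{\ge-1}$ of the two-point algebra. Hence there is always an almost-grading with components of bounded dimension. All subalgebras of $\Vect(X)$ are finitely generated \cite[Thm.~15]{M3}.

(b) The ideals of $\g\otimes\C[X]$ come from ideals of $\C[X]$. The positive and the negative part of $\C[X]$ are finitely generated algebras (without unit) and $\g$ is perfect, so $L_\pm$ are finitely generated. The functions of degree at least $n$ have no common zero on $X$. Hence $L=[L_{\ge n},L]$.
\end{proof}

\begin{definition}\label{D:types}
A Lie algebra is \emph{of vector field type} if it is isomorphic to a subalgebra of finite codimension of some $\Vect(X)$. It is \emph{of current type} if it is isomorphic to a subalgebra of $(\g\otimes\C(X))^\Gamma$ which is commensurable with $(\g\otimes\C[X])^\Gamma$. Here $\g$ is a finite-dimensional simple Lie algebra, and $\Gamma$ is a (possibly trivial) group of diagram automorphisms of $\g$ which acts faithfully on $X$.
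\end{definition}

\subsection{The classification}

\begin{theorem}\label{T:simple}
An infinite dimensional simple Lie algebra $L$ admits an almost-grading of finite type if and only if $L\cong\Vect(X)$ for a smooth irreducible affine curve $X$. For every such almost-grading the set of punctures is a disjoint union $I\cup O$, such that $L_+$ (resp. $L_-$) is commensurable with the algebra of vector fields having poles only in $O$ (resp. $I$).
\end{theorem}

One of the sets $I$ and $O$ may be empty, as it is for $\C[z]\ddz$.

\begin{theorem}\label{T:main}
Every non-zero Lie algebra with a polar almost-grading of finite type has a quotient of vector field type or of current type. In particular, if it is just infinite then it is itself of vector field type or of current type.
\end{theorem}

Polarity cannot be omitted from Theorem \ref{T:main}. The positively graded algebra with basis $e_n$, $n\ge1$, whose only non-zero brackets are $[e_1,e_n]=e_{n+1}$, $n\ge2$, is of finite type and solvable.

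In Sections \ref{S:unip}--\ref{S:local} we fix a Lie algebra $L\ne0$ with a polar almost-grading of finite type.

\section{Unipotent subalgebras}\label{S:unip}

\subsection{Consequences of polarity}

\begin{lemma}\label{L:polar}
Let $n>R$.
\newline
(a) For $0\ne\xi\in L'$ we have $L_{\ge n}\,\xi\ne0$, and $\dim U(L_+)\xi=\infty$.
\newline
(b) $L=L_{\ge n}+[L_{\ge n},L]$. In particular, no proper ideal contains $L_{\ge n}$.
\end{lemma}

\begin{proof}
(a) Assume $L_{\ge n}\xi=0$. For $m\ll0$ the value $\xi([L_m,L_j])$ can be non-zero only if $j\ge n$, hence $L_m\xi=0$. So the stabilizer of $\xi$ has finite codimension, and by polarity it is $L$. But then $\ker\xi$ is a subalgebra which violates polarity. The second claim follows, because $L_{\ge n}$ moves the support of $\xi$ out of any given finite set of degrees if $n$ is large.

(b) Set $X_n=L_{\ge n}+[L_{\ge n},L]$. For $x\in L$ there is a $c$ with $[x,X_{n+c}]\subseteq X_n$ for all $n$. Hence $\fa=\bigcap_nX_n$ is an ideal. Let $\xi\ne0$ be supported in the degrees $[-k,k]$. By (a) there are homogeneous elements $u\in L_{\ge n}$ and $y$ with $\xi([u,y])\ne0$, and then $[u,y]\in L_{[-k-2R,k+2R]}$. Thus $X_n\cap L_{[-k-2R,k+2R]}$ projects onto $L_{[-k,k]}$. These finite-dimensional spaces stabilize as $n$ grows, so the same is true for $\fa$. As $\dim L_{[-k,k]}=O(k)$, the difference $\dim L_{[-k-2R,k+2R]}-\dim L_{[-k,k]}$ is bounded along an infinite sequence of $k$. Therefore $\fa$ has finite codimension. By polarity the subalgebra $\fa+L_{\ge n}\subseteq X_n$ equals $L$.
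\end{proof}

For $0\ne\xi\in L'$ let $o(\xi)$ be the least degree in the support of $\xi$. By \eqref{E:shift},
\begin{equation}\label{E:order}
b\xi=0\quad\text{or}\quad o(b\xi)>o(\xi),\qquad b\in L_- .
\end{equation}
If $P\supseteq L_+$ is a subalgebra then $o(\xi)\le R$ on $P^\perp$. Hence $P\cap L_-$ acts locally nilpotently on $P^\perp$.

\subsection{The class $\cU$}
Let $\cU$ be the set of subalgebras $Z\supseteq L_+$ such that $L/Z$ is a unipotent $Z$-module and $Z^\perp\ne0$. Polarity gives $L\ne L_+$, so $L_+\in\cU$ by \eqref{E:shift}.

The next lemma is modelled on the fact, familiar from the graded theory \cite{M1,M2}, that a finitely generated graded simple Lie algebra has a non-zero component of degree zero.

\begin{lemma}\label{L:genus}
For $Z\in\cU$ we have $Z+L_-\ne L$.
\end{lemma}

\begin{proof}
Assume $Z+L_-=L$ and consider
\[
\mathcal C=\{\xi\in L'\mid \xi(L_-)=0,\ \xi([Z,Z])=0\}.
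\]
This space is finite-dimensional, since $L_+$ is finitely generated. We show that it is not zero. Choose $0\ne\xi_0\in Z^\perp$ annihilated by $Z\cap L_-$. By Lemma \ref{L:polar} there is a finite-dimensional submodule $E\subseteq L/Z$ such that $\xi_0|_E$ is not $Z$-invariant. The image of $Z$ in $\End E$ is nilpotent, and the stabilizer of $\xi_0|_E$ is a proper subalgebra of it. This stabilizer therefore lies in an ideal of codimension one. We obtain a non-zero character of $Z$ which vanishes on $Z\cap L_-$, and on $L_{\ge n}$ for large $n$. Its extension by zero on $L_-$ lies in $\mathcal C$.

Choose $0\ne\xi\in\mathcal C$ with $o(\xi)$ maximal. We prove $b\xi=0$ for $b\in L_-$ by induction on the height of $b$ in $L/Z$. In any case $b\xi$ vanishes on $L_-$. If $b\in Z$ it also vanishes on $Z$, and we are done. Otherwise write $[b,z]=z''+b'$ for $z\in Z$, with $z''\in Z$ and $b'\in L_-$. The height of $b'$ is smaller than that of $b$, so $\xi([[b,z],z'])=0$ for all $z'\in Z$. By the Jacobi identity $b\xi\in\mathcal C$, and \eqref{E:order} forces $b\xi=0$.

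Now $\xi$ vanishes on $[L_-,L]+[Z,Z]=[L,L]$. This contradicts Lemma \ref{L:polar}.
\end{proof}

\begin{lemma}\label{L:rank}
Let $L_+\subseteq A\subseteq P$ be subalgebras with $P=P^{\perp\perp}$. Assume that $L/P$ is locally finite over $P$ and unipotent over $A$, and that $A+(P\cap L_-)$ has codimension at most $g$ in $P$. Let $P^u$ be the ideal of those elements of $P$ which annihilate all simple subquotients of $L/P$. Then $\dim P/P^u\le f(g)$, where $f(g)$ depends only on $g$ and $f(0)=0$.
\end{lemma}

\begin{proof}
The image $\fr$ of $P$ in a finite sum of simple subquotients is reductive. The elements of $A$ act nilpotently. So do those of $P\cap L_-$, since $P^\perp$ separates the points of $L/P$. A subalgebra of $\fr$ consisting of nilpotent operators lies in the nilradical of a Borel subalgebra of $[\fr,\fr]$. Hence two such subalgebras span a subspace whose codimension is at least the rank of $\fr$. So we may take for $f(g)$ the maximal dimension of a reductive Lie algebra of rank at most $g$.
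\end{proof}

\subsection{An extremal subalgebra}
Choose $Z_0\in\cU$ such that the (finite) codimension of $Z_0+L_-$ is minimal. Choose a finitely generated subalgebra $A$ with $L_+\subseteq A\subseteq Z_0$ and $A+L_-=Z_0+L_-$. By minimality and Lemma \ref{L:genus},
\begin{equation}\label{E:A}
Z\subseteq A+L_-\ne L\qquad\text{for all $Z\in\cU$ containing $A$}.
\end{equation}

For an $A$-submodule $M\subseteq L'$ let $\ell(M)$ be the supremum of the lengths $r$ of chains $M_0\subset\dots\subset M_r\subseteq M$ of finitely generated submodules with infinite dimensional successive quotients. We have $\ell(L')<\infty$. Indeed, let $E_k$ be the span of the words of length at most $k$ in the generators of $A$, applied to generators of all the $M_i$. The image of $E_k\cap M_i$ in $M_i/M_{i-1}$ has dimension at least $k$. So $rk\le\dim E_k\le C_0k+O(1)$, where $C_0$ does not depend on the chain.

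\begin{proposition}\label{P:Z}
There is a $Z\in\cU$ containing $A$ with the following properties.
\newline
(a) $\ell({Z'}^\perp)=\ell(Z^\perp)$ for all $Z'\in\cU$ containing $Z$.
\newline
(b) $Z=M^\perp$ for a finitely generated $A$-submodule $M\subseteq L'$.
\end{proposition}

\begin{proof}
Choose $W\in\cU$ containing $A$ with $\ell(W^\perp)$ minimal. It is enough to find a $Z\in\cU$ which contains $W$ and satisfies (b). For $n>R$ set
\[
H_n=(W+L_{\le-n})^\perp,\qquad M_n=U(W)H_n,\qquad W^{(n)}=M_n^\perp .
\]
The spaces $H_n$ are finite-dimensional and exhaust $W^\perp$. We have $W=A+(W\cap L_-)$ by \eqref{E:A}, and $W\cap L_-$ preserves $H_n$. Hence $M_n=U(A)H_n$. As $\ell(L')<\infty$, the quotients $M_{n+1}/M_n$ and $W^{(n)}/W^{(n+1)}$ are finite-dimensional for large $n$.

First we show that $W^{(n)}$ is a subalgebra. It is a $W$-module between $W$ and $W+L_{\le-n}$. Let $b\in W^{(n)}\cap L_{\le-n}$ and $\xi\in H_n$. Then $b\xi$ vanishes on $L_{\le-n}$, and on $W$ because $[b,W]\subseteq W^{(n)}$. So $bH_n\subseteq H_n$, and hence $W^{(n)}H_n\subseteq M_n$. From $z(w\eta)=w(z\eta)+[z,w]\eta$ it follows by induction that $W^{(n)}$ preserves $M_n$. Thus it preserves $M_n^\perp=W^{(n)}$.

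Next choose a $W$-submodule $V=W+F$, $\dim F<\infty$, which generates $L$. Choose $d\ge 0$ with $[F,L_{\le-n-d}]\subseteq L_{\le-n}$ for all $n$. We claim that
\begin{equation}\label{E:VW}
[V,W^{(n+d)}]\subseteq V+W^{(n)}\qquad\text{for large $n$}.
\end{equation}
Let $W_1$ be the kernel of the action of $W$ on $V/W$, and write $W_1^\perp=W^\perp\oplus E$ with $\dim E<\infty$. For large $n$ we have $FH_n\subseteq(W_1+L_{\le-n-d})^\perp=H_{n+d}\oplus E$, and the generators of $A$ map $E$ into $H_n\oplus E$. Then $M_{n+d}\oplus E$ is an $A$-module, and so
\[
VM_n\subseteq U(A)VH_n\subseteq M_{n+d}\oplus E .
\]
If $\xi\in M_n\cap V^\perp$ then $V\xi\subseteq W^\perp$, hence $V\xi\subseteq M_{n+d}$. Thus $M_n\cap V^\perp$ vanishes on $[V,W^{(n+d)}]$. The annihilator of $M_n\cap V^\perp$ is $V+W^{(n)}$, and \eqref{E:VW} follows.

Fix a large $n$ and set $Z=W^{(n+d)}$ and $M=M_{n+d}\ne0$. By \eqref{E:VW}, $V+W^{(n)}$ is a $Z$-module. It is finite-dimensional modulo $Z$ and generates $L$. By Section \ref{SS:weis}, $Z$ acts locally finitely on $L/Z$. Since $Z=A+(Z\cap L_-)$, Lemma \ref{L:rank} with $g=0$ shows that the action is unipotent.
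\end{proof}

\section{The construction of a puncture}\label{S:point}

\subsection{A minimal submodule}
Fix $Z$ and $M$ as in Proposition \ref{P:Z}. We call a subspace \emph{small} if it contains $Z$ with finite codimension. The module $Y=L/Z$ is infinite dimensional by Lemma \ref{L:polar}. If $y\in Y$ is annihilated by all products of $k$ elements of $A$, then $y$ is determined by the values on it of the forms $a_1\cdots a_j\xi$, $j<k$, where the $a_i$ are generators of $A$ and $\xi$ is a generator of $M$. By linear growth such $y$ form a space of dimension $O(k)$. In particular, the space $Y_k$ of vectors of height at most $k$ (with respect to $Z$) satisfies
\begin{equation}\label{E:Yk}
\dim Y_k\le Ck
\end{equation}
for some constant $C$.

For an infinite dimensional submodule $T\subseteq Y$ the sequence $T_k=T\cap Y_k$ is strictly increasing, so $\dim T_k\ge k$. Hence the intersection of a chain of infinite dimensional submodules is infinite dimensional. By Zorn's lemma there is an infinite dimensional submodule $T$ all of whose proper submodules are finite-dimensional. We fix such a $T$, and denote its preimage in $L$ by $\Lambda$. The module $T$ has no non-zero finite-dimensional quotient. In particular $ZT=T$.

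Let $\cE$ be the quotient of $\End T$ by the ideal of operators of finite rank. Every linear map $T\to T/T_c$ defines an element of $\cE$. Let $\cD\subseteq\cE$ consist of the classes of those maps $T\to T/T_c$, $c$ arbitrary, which generate a finite-dimensional unipotent $Z$-submodule of $\Hom(T,T/T_c)$ annihilated by some $L_{\ge n}$. Such a map raises heights by a bounded amount. The space $\cD$ is a unipotent $Z$-module under the commutator.

The proof of the next lemma follows the idea of Joseph's proof of Bernstein's inequality, see \cite[Ch.~8]{KL}.

\begin{lemma}\label{L:bernstein}
There is an $n$ such that $L_{\ge n}$ annihilates all of $\cD$.
\end{lemma}

\begin{proof}
Assume the contrary. The annihilator $\fa\subseteq Z$ of a finite-dimensional submodule of $\cD$ contains some $L_{\ge n}$. Hence it acts non-trivially on a larger finite-dimensional submodule $X$. The image of $\fa$ in $\End X$ is a unipotent $Z$-module. Choose $u\in\fa$ and $\varphi\in X$ with $[u,\varphi]\ne0$, such that the sum of the heights of $\varphi$ and of the image of $u$ is minimal. By the Jacobi identity $[u,\varphi]$ is $Z$-invariant. Doing this three times we get $u_i\in Z$ and $\varphi_i\in\cD$, $i=1,2,3$, with
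\begin{equation}\label{E:rel}
[u_i,\varphi_i]=\delta_i\ne0,\qquad [u_i,\varphi_j]=0\quad(j<i),\qquad [u_i,\delta_j]=0\quad(\text{all }i,j),
\end{equation}
where the $\delta_i$ are $Z$-invariant.

Take a representative $T\to T/T_c$ of $\delta_i$ as in the definition of $\cD$. Its commutators with $Z$ form a finite-dimensional space of maps of finite rank, so they vanish after enlarging $c$. The representative is then a homomorphism of infinite rank. It is therefore surjective with finite-dimensional kernel. So $\delta_i$ has an inverse $\delta_i'$ in $\cE$ which raises heights by a bounded amount.

Now choose representatives in $\End T$, and a constant $c\ge1$, such that $\varphi_i,\delta_i,\delta_i'$ map each $T_j$ into $T_{j+c}$, and such that the equations in \eqref{E:rel} and $\delta_i'\delta_i=1$ hold up to operators with image in $T_c$. Consider a non-trivial linear combination
\[
\Phi=\sum_{0\le p,q,r\le k}\lambda_{pqr}\,\varphi_1^p\varphi_2^q\varphi_3^r,\qquad k\ge1,
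\]
and let $(r,q,p)$ be lexicographically maximal with $\lambda_{pqr}\ne0$. The relations give
\[
{\delta_3'}^{r}{\delta_2'}^{q}{\delta_1'}^{p}\cdot(\ad u_1)^p(\ad u_2)^q(\ad u_3)^r\,\Phi
=p!\,q!\,r!\,\lambda_{pqr}\cdot\mathrm{id}+\varepsilon .
\]
The error $\varepsilon$ is a sum of products in which one factor has image in $T_c$ and at most $6k$ other factors raise heights. So its image lies in $T_{7ck}$. If $\Phi$ vanished on $T_{8ck}$ then so would the left hand side, because the $u_i$ preserve this space. This would give $T_{8ck}\subseteq T_{7ck}$, which is false. Hence the $(k+1)^3$ monomials are linearly independent in $\Hom(T_{8ck},T_{11ck})$. By \eqref{E:Yk} this space has dimension $O(k^2)$, a contradiction.
\end{proof}

\subsection{The action of $L$ on the minimal submodule}

\begin{proposition}\label{P:comm}
For every small $Z$-submodule $V\subseteq L$ we have $[V,\Lambda]\subseteq\Lambda+V$. In particular, $\Lambda$ is a subalgebra.
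\end{proposition}

\begin{proof}
For a $Z$-submodule $N\supseteq\Lambda$ let $K(N)$ be the set of $x\in L$ such that $[x,\Lambda]$ has finite-dimensional image in $L/N$. It is a $Z$-submodule containing $Z$.

Suppose $K(N)\ne L$, and choose $x\notin K(N)$ with $[Z,x]\subseteq K(N)$. The submodule $V=Z+U(Z)x$ is small. There is a small submodule $E\supseteq V$ with $[V\cap K(N),\Lambda]\subseteq N+E$. Then $\ad x$ induces a $Z$-homomorphism $T\to L/(N+E)$. Its image is infinite dimensional, so its kernel is finite-dimensional. Set $N'=N+E+[x,\Lambda]$. The height of a bracket is at most the sum of the heights of its entries. Therefore
\[
\dim\big((N'/Z)\cap Y_k\big)\ \ge\ \dim\big((N/Z)\cap Y_k\big)+k-O(1).
\]
If we start with $N=\Lambda$ and repeat the step from $N$ to $N'$, then by \eqref{E:Yk} we arrive at $K(N)=L$ after at most $C$ steps.

Consider one step. For a small submodule $V'\subseteq K(N')$ choose a small submodule $E'\supseteq E+V'$ with $[V',\Lambda]\subseteq N'+E'$. The bracket induces a $Z$-homomorphism
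\[
(V'/Z)\otimes T\ \to\ (N'+E')/(N+E').
\]
Via $\ad x$ the target is the quotient of $T$ by a finite-dimensional submodule. In this way we get a $Z$-homomorphism $K(N')\to\cD$ with kernel $K(N)$. By Lemma \ref{L:bernstein} some $L_{\ge n}$ annihilates $K(N')/K(N)$.

Consequently some $L_{\ge n}$ acts nilpotently on $L/K(\Lambda)$. By Lemma \ref{L:polar}(b) this means $K(\Lambda)=L$. So for every small submodule $V$ the homomorphism $(V/Z)\otimes T\to L/(\Lambda+V)$ has finite-dimensional image. Its source has a finite filtration with quotients isomorphic to $T$, and hence has no non-zero finite-dimensional quotient. Thus the homomorphism is zero.
\end{proof}

Every $\ad x$ preserves $\Lambda$ and $Z$ up to finite-dimensional spaces. We obtain a homomorphism of Lie algebras
\[
\rho:L\to\cE .
\]

\begin{corollary}\label{C:rho}
(a) $\rho(L_{\ge n})\ne0$ for all $n$.
\newline
(b) $\rho(L)$ commutes with $\cD$.
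\end{corollary}

\begin{proof}
(a) Otherwise $\rho=0$ by Lemma \ref{L:polar}(b). Since $A$ is finitely generated, $AT$ is then finite-dimensional. So for some $k$ all products of $k$ elements of $A$ annihilate $T$. We saw before \eqref{E:Yk} that this forces $\dim T<\infty$.

(b) Let $V$ be a small submodule, and let $X\subseteq\Hom(T,T/T_c)$ be a finite-dimensional module as in the definition of $\cD$. By Proposition \ref{P:comm} the bracket gives a $Z$-homomorphism $V\otimes T\to\Lambda/(\Lambda\cap V)$. So for large $c'$ the commutator is a $Z$-homomorphism $V\otimes X\to\Hom(T,T/T_{c'})$. It maps $Z\otimes X$ into the image of $X$. Hence its image is a finite-dimensional unipotent module. This image is annihilated by $L_{\ge n}$ for large $n$, as $[u,[x,\varphi]]=[[u,x],\varphi]+[x,[u,\varphi]]$. Thus $\cD$ is an $L$-module. By Lemma \ref{L:bernstein} and Lemma \ref{L:polar}(b) it is a trivial one.
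\end{proof}

\subsection{A chain condition}

\begin{proposition}\label{P:acc}
The algebra $\Lambda$ is not the union of an increasing sequence of small subalgebras. Hence every increasing sequence of small subalgebras of $\Lambda$ is stationary.
\end{proposition}

\begin{proof}
Assume $\Lambda=\bigcup_jP_j$ with small subalgebras $P_1\subseteq P_2\subseteq\cdots$. Let $V$ be a small submodule. By Proposition \ref{P:comm} we have $[P_j,V]\subseteq V+P_i$ for some $i\ge j$, and then $V+P_i$ is a $P_j$-module. So $P_j$ acts locally finitely on $L/P_j$. Moreover $P_j=P_j^{\perp\perp}$, since this holds for $Z$. Let $g$ be the codimension of $A+L_-$. Lemma \ref{L:rank} shows that the subalgebra $Q_j=Z+P_j^u$ has codimension at most $f=f(g)$ in $P_j$.

The algebra $Q_j$ acts unipotently on $L/P_j$ and on $P_j/Q_j$. The space $Q_j^\perp$ has finite codimension in the infinite dimensional space $Z^\perp$. Thus $Q_j\in\cU$, and $Q_j\subseteq A+L_-$ by \eqref{E:A}. Products of $f$ elements of $Z$ map $P_j$ into $Q_j$. As $ZT=T$, the $Q_j$ span $\Lambda$. Hence $\Lambda\subseteq A+L_-\ne L$, and so $\Lambda^\perp\ne0$.

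By Proposition \ref{P:comm} every $Z$-submodule of $L/\Lambda$ is a $\Lambda$-submodule. On a one-dimensional subquotient $\Lambda$ acts by a character which vanishes on $Z+[Z,\Lambda]=\Lambda$. Therefore $\Lambda\in\cU$.

But $M$ is finitely generated and separates the points of $T$, so $M/(M\cap\Lambda^\perp)$ is infinite dimensional. By adding $M$ to the last term we can prolong any chain in the definition of $\ell(\Lambda^\perp)$. Thus $\ell(\Lambda^\perp)<\ell(Z^\perp)$, which contradicts Proposition \ref{P:Z}(a). The second claim follows from the minimality of $T$.
\end{proof}

\section{The local algebra}\label{S:local}

\subsection{Completion}
Choose a small submodule $Z+F$ which generates $L$, and let $(Z_k)$ be its filtration as in Section \ref{SS:weis}. Every $Z_k$ contains some $L_{\ge n}$. We have
\begin{equation}\label{E:Zk}
\dim Z_{-k}/Z_k=O(k).
\end{equation}
Indeed, $Z_{-k}/Z$ is spanned by brackets of at most $k$ elements of $F$. As $Z=M^\perp$, the subspace $Z_1$ is cut out in $Z$ by finitely many forms $\eta\in L'$. Then $Z_k$ is cut out in $Z$ by the forms $x_1\cdots x_j\eta$ with $x_i\in F$ and $j<k$. So \eqref{E:Zk} follows from linear growth.

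Let $\Lh=\varprojlim L/Z_k$, and let $\Zh,\Zh_k,\Lah$ be the closures of the images of $Z,Z_k,\Lambda$. The algebra $\Zh$ is open, linearly compact and pro-nilpotent, and $\Lah/\Zh=T$. Propositions \ref{P:comm} and \ref{P:acc} and the map $\rho$ carry over to the completion. The word \emph{small} now refers to $\Zh$.

The ideal $N=\Lah\cap\ker\rho$ of $\Lah$ is contained in a small subspace. Otherwise $N+\Zh=\Lah$. For $x_1,\dots,x_r\in N$ take a small submodule of $\Lah$ containing all $x_i$ and all $[x_i,\Lah]$. It contains the subalgebra generated by $\Zh$ and the $x_i$. So $\Lah$ would be an increasing union of small subalgebras, against Proposition \ref{P:acc}. Conversely, every ideal of $\Lah$ which is contained in a small subspace lies in $N$. Hence $N$ is closed and linearly compact. We set
\[
S=\Lah/N ,
\]
and write again $Z$ and $Z_k$, $k\ge0$, for the images of $\Zh$ and $\Zh_k$ in $S$. By construction and Corollary \ref{C:rho}(a) the following holds.
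\begin{itemize}
\item[(S1)] $S/Z$ is infinite dimensional, and its proper $Z$-submodules are finite-dimensional. Increasing sequences of small subalgebras are stationary.
\item[(S2)] All $Z_k$ are non-zero. If $[x,S]$ lies in a small subspace then $x=0$. In particular, $\fa+Z=S$ for every non-zero ideal $\fa$ of $S$.
\end{itemize}

The algebra $\Lh$ need not act on $S$, but it acts on an ideal of $S$. Consider the open subspaces $X_k=\Zh_k+[\Zh_k,\Lah]$ and their intersection $J$. By Proposition \ref{P:comm} we have $[\Zh_{-c},X_k]\subseteq X_{k-c}$ for $k\ge c\ge0$. So $J$ is a closed ideal of $\Lh$. By Corollary \ref{C:rho}(a) the submodule $\Zh_kT$ is infinite dimensional, hence $X_k+\Zh=\Lah$. Linear compactness gives $J+\Zh=\Lah$. Therefore the image $\Jb$ of $J$ in $S$ is a non-zero closed ideal. For any non-zero closed ideal $\fa$ of $S$ the image of $X_k$ lies in $\fa+Z_k$ by (S2), so $\Jb\subseteq\fa$. Thus $\Jb$ is the smallest non-zero closed ideal of $S$. Since $J\cap N=J\cap\ker\rho$ is an ideal of $\Lh$, the algebra $\Lh$ acts continuously on $\Jb\cong J/(J\cap N)$ by derivations.

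\begin{theorem}\label{T:local}
As a topological Lie algebra, $\Jb$ is isomorphic to $\C((z))\ddz$ or to a completed loop algebra.
\end{theorem}

The proof takes the rest of this section. By (S1) there is a maximal element $P$ among the small subalgebras of $S$ which act locally finitely on the quotient $S/P$. Choose $V\supset P$ such that $V/P$ is a finite-dimensional simple $P$-module. Let $Q$ be the subalgebra generated by $V$. By (S1), either $Q$ is small or $Q=S$. Let $(P_k)$ be the filtration of $Q$ from Section \ref{SS:weis}, and $G$ its graded algebra. If $V$ lies in the image of $\Zh_{-c}\cap\Lah$, then $P_{-k}$ lies in the image of $\Zh_{-ck}\cap\Lah$, and $P_k\supseteq Z_{ck}$. So \eqref{E:Zk} gives $\sum_{|n|\le k}\dim G_n=O(k)$.

\subsection{The associated graded algebra}

\begin{lemma}\label{L:maxideal}
Let $H$ be a $\Z$-graded Lie algebra with finite-dimensional components. Let $\fj\ne0$ be a perfect graded ideal which is generated, as an ideal of itself, by one component $\fj_m$. Then $\fj$ has maximal graded ideals, and they are stable under $H_0$.
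\end{lemma}

\begin{proof}
They exist by Zorn's lemma. The quotients are graded simple and non-abelian, so $\fj$ maps onto the direct sum of any finite number of them. Each quotient is non-zero in degree $m$. Hence there are at most $\dim\fj_m$ maximal graded ideals. For $x\in H_0$ the group $\exp(\C\ad x)$ permutes this finite set and therefore acts trivially on it.
\end{proof}

\begin{lemma}\label{L:graded}
Assume $G_k\ne0$ for all $k\ge0$, and let $\fj$ be the ideal of $G$ generated by $G_{-1}$. Then $\fj$ is perfect and has a unique maximal graded ideal $\fm$. It is an ideal of $G$ and lies in degrees $\le-2$. The algebra $G/\fm$ acts faithfully on $\fs=\fj/\fm$. Either $\fs$ is a loop algebra, or $\dim G_{-1}=1$.
\end{lemma}

\begin{proof}
By transitivity $\fj_k\supseteq[G_{-1},G_{k+1}]\ne0$ for $k\ge0$, and $[[G_{-1},\fj_1],G_{-1}]$ is a non-zero $G_0$-submodule of $G_{-1}$. So it equals $G_{-1}$. Hence the ideal of $\fj$ generated by $G_{-1}$ is perfect. A perfect ideal of an ideal of $G$ is an ideal of $G$, so this ideal is $\fj$, and Lemma \ref{L:maxideal} applies.

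A maximal graded ideal of $\fj$ is $G_0$-stable and does not contain $G_{-1}$. So it meets $G_{-1}$ trivially, and by transitivity it lies in degrees $\le-2$. The sum of all of them is thus proper, i.e. there is only one, $\fm$. For homogeneous $x\in G$ the space $\fm+[x,\fm]$ is a graded ideal of $\fj$ whose degrees are bounded above. So it equals $\fm$. The faithfulness follows from transitivity and from $G_{<0}\subseteq\fj$. The last claim is Theorem \ref{T:mathieu}.
\end{proof}

\subsection{The vector field case}

\begin{lemma}\label{L:codim}
If $Q\ne S$ then $\dim Q/P=1$, and $P$ acts non-trivially on $Q/P$.
\end{lemma}

\begin{proof}
Assume first that $G_k\ne0$ for all $k\ge0$. As $G_{<0}$ is finite-dimensional, $\fs$ is not a loop algebra. So $\dim V/P=1$. Then $V$ is a subalgebra, i.e. $Q=V$, and $G_0\ne0$ acts faithfully on $Q/P$.

Now assume $G_k=0$ for some $k\ge0$. Then $\fn=P_k$ is an open ideal of $Q$. By the maximality of $P$ the largest locally finite $Q$-submodule of $S/Q$ is proper, hence finite-dimensional. By (S1) the quotient $T'$ of $S/Q$ by this submodule is an infinite dimensional simple $Q$-module. Let $\sigma$ be a simple $\fn$-submodule of some finite-dimensional $P$-submodule of $T'$. Let $\fk$ be its annihilator in $U(\fn)$, and set
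\[
P'=\{q\in Q\mid[q,\fk]\subseteq\fk\},\qquad W=\{y\in T'\mid\fk y=0\}.
\]
Derivations of a finite-dimensional complex associative algebra preserve its maximal ideals. Hence the subalgebra $P'$ contains $P$. The $P'$-module $W$ is annihilated by some $Z_j$, so it is finite-dimensional by (S2) and (S1).

The natural map $U(Q)\otimes_{U(P')}W\to T'$ is onto. It is injective by an argument of Blattner \cite{Bla}, which we recall. Let $q_1,\dots,q_r$ be a basis of $Q$ modulo $P'$. The maps $m\mapsto[m,q_i]$ are linearly independent bimodule homomorphisms from $\fk$ to the simple bimodule $U(\fn)/\fk=\End\sigma$. So there are $m_j\in\fk$ with $[m_j,q_i]\equiv\delta_{ij}$ modulo $\fk$. On the associated graded space $\C[q_1,\dots,q_r]\otimes W$ of the induced module, $m_j$ acts as $\partial/\partial q_j$. Thus every non-zero submodule meets $W$, and the map is injective.

By \eqref{E:Zk} the module $T'$ has linear growth. Hence $r=1$. As $V$ generates $Q$, it is not contained in $P'$, so $V\cap P'=P$. Again we get $\dim V/P=1$, $Q=V$, and also $P'=P$. Write $Q=P+\C\partial$, so that $T'=\C[\partial]\otimes W$. Let $\tau$ be the derivative with respect to the variable $\partial$ on this space. If $P$ were an ideal of $Q$, then $\tau$ would commute with $P$, by the formula
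\begin{equation}\label{E:leibniz}
p\,\partial^jw=\sum_i\binom ji\,\partial^{j-i}\big((-\ad\partial)^ip\big)w .
\end{equation}
Since $T'$ is the quotient of $T$ by a finite-dimensional submodule, $\tau$ would define an element of $\cD$. It would commute with $\rho(\Lh)=\rho(L)+\rho(\Zh)$ by Corollary \ref{C:rho}(b). This contradicts $[\tau,\partial]=1$.
\end{proof}

\begin{lemma}\label{L:witt}
If $Q\ne S$ then $\Jb=S\cong\C((z))\ddz$.
\end{lemma}

\begin{proof}
Choose $h\in P$ which acts as $-1$ on $Q/P$. As $\Jb+Z=S$ and $Z$ acts trivially on $Q/P$, we may take $h\in\Jb$. The action of $Q$ on $S/Q$ is not locally finite. So by (S1) there is a small $P$-submodule $V_1\supseteq Q$ which generates $S$ as a $Q$-module. The filtration defined by $P$ and $V_1$ consists of $h$-stable open subspaces, and their intersection is zero by (S2). Hence $S$ decomposes topologically into generalized eigenspaces $S_\mu$ of $\ad h$. Choose $\partial\in S_{-1}$ with $Q=P+\C\partial$. Then $S=\sum_j(\ad\partial)^jV_1$. So the eigenvalues on $S/P$ have bounded multiplicities and lie in $\Omega-\Z_{\ge0}$ for a finite set $\Omega\subset\C$.

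Let $P''$ be the open subalgebra of $P$ which acts trivially on $V_1/Q$. If $q\in Q$ and $(\ad\partial)^jq\in P''$ for all $j\ge0$, then \eqref{E:leibniz} shows $[q,S]\subseteq Q$, and so $q=0$. Thus the maps $(\ad\partial)^j$ embed $Q$ into $\prod_{j\ge0}Q/P''$. After enlarging $\Omega$, the eigenvalues on $Q$ therefore have bounded multiplicities and lie in $\Omega+\Z_{\ge0}$. Apply a $\Q$-linear map $\C\to\Q$ with $1\mapsto1$ to the eigenvalues and clear denominators. This turns the dense subalgebra $H=\bigoplus_\mu S_\mu$ into a $\Z$-graded algebra with components of bounded dimension. Its degrees are unbounded in both directions.

The subalgebra $\fj$ generated by the $S_\mu$, $\mu\ne0$, is an ideal of $H$, and $H=\fj+H_0$. The closure of $\fj$ contains $\Jb$. Conversely, $S/\Jb$ is a quotient of the pro-nilpotent algebra $Z$, so $\fj\subseteq\Jb$. Hence $\fj$ is dense in $\Jb$ and $h\in\fj$. It follows that $\fj$ is perfect and is generated by $h$ as an ideal of itself. By Lemma \ref{L:maxideal} it has a maximal graded ideal, which is an ideal of $H$. The closure of this ideal does not contain $h$, so it is zero. Thus $\fj$ is graded simple.

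An inner derivation of a loop algebra has only finitely many eigenvalues. So by Theorem \ref{T:mathieu}, $\fj$ is the Witt algebra. All its derivations are inner. Its centralizer in $S$ is a closed ideal which does not contain $\Jb$, hence is zero. Therefore $H=\fj$, and $S$ is its completion in the direction of positive degrees.
\end{proof}

\subsection{The current algebra case}

\begin{lemma}\label{L:loop}
If $Q=S$ then $\Jb$ is a completed loop algebra.
\end{lemma}

\begin{proof}
By (S2) the $P_k$ are non-zero and have zero intersection. So they define the topology of $S$, and $G_k\ne0$ for all $k\ge0$. As $V$ is not a subalgebra, $\dim G_{-1}>1$. Hence the algebra $\fs$ of Lemma \ref{L:graded} is a loop algebra.

By Proposition \ref{P:trivial}, $\fs$ acts trivially on $\fm/[\fm,\fm]$. So $\fj/[\fm,\fm]$ is a perfect graded central extension of $\fs$, whose kernel lies in negative degrees. But the kernel of the universal central extension of $\fs$ has degree zero \cite{Gar,Wil}. Thus $\fm=[\fm,\fm]$, and $\fm=0$ for reasons of degree. We obtain $\fs\subseteq G\subseteq\Der\fs$.

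Choose a linear map $\fs\to S$ which lifts each $\fs_n\subseteq P_n/P_{n+1}$ to $P_n$. Suppose that it is a homomorphism up to terms which raise the filtration degree by at least $m\ge1$. The leading part of these terms is a two-cocycle of $\fs$ with values in $G$, homogeneous of degree $m$. By Proposition \ref{P:H2} it is a coboundary. So we can correct the map by terms of degree $m$ and pass to $m+1$. The corrections converge. We obtain a homomorphism, which extends to a closed embedding of the completed loop algebra $\widehat\fs$ into $S$.

The Cartan subalgebra of $\fs$ has finitely many weights on $G$, and only the weight zero on $G/\fs$. Hence the generalized weight spaces of $S$ for non-zero weights are those of $\widehat\fs$. They generate an ideal of $S$, and they generate $\widehat\fs$. So $\widehat\fs$ is a simple closed ideal of $S$, i.e. $\widehat\fs=\Jb$.
\end{proof}

Lemmas \ref{L:witt} and \ref{L:loop} prove Theorem \ref{T:local}.

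\section{Recovering the curve}\label{S:curve}

\subsection{Subalgebras of the local algebras}
For subalgebras of a given $\Vect(X)$ the first assertion of the next proposition is the main theorem of \cite{BI}. Here no curve is given in advance. We use an identity which is basic in the work of Razmyslov \cite{Raz}.

\begin{proposition}\label{P:vect}
Let $\fl\subseteq\C((z))\ddz$ be an infinite dimensional, finitely generated subalgebra of linear growth. Then $\fl$ has finite codimension in $\Vect(X)$ for a smooth affine curve $X$ whose function field is generated by the ratios of elements of $\fl$. If $\fl$ is simple then $\fl=\Vect(X)$.
\end{proposition}

\begin{proof}
Consider the algebra $\cO=\{f\in\C((z))\mid f\fl\subseteq\fl\}$. For $x_i=f_i\ddz$ we have
\[
\sum_{\pi\in S_3}\operatorname{sgn}(\pi)\,[x_{\pi(1)},[x_{\pi(2)},[x_{\pi(3)},y]]]=-2\,\mathrm{Wr}(f_1,f_2,f_3)\,y ,
\]
where $\mathrm{Wr}$ is the Wronskian. Indeed, the left hand side is alternating in the $f_i$ and contains three derivatives in total, and the constant is found from $1,z,z^2$. Fix two independent elements $x_1,x_2\in\fl$. The Wronskian, as a function of $x_3$, has a two-dimensional kernel. So $\cO$ contains a non-constant Wronskian $w$.

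Multiplication by $w$ is a fixed polynomial in inner derivations. By linear growth $\fl$ therefore has finite rank over $\C[w]$. As $\cO$ embeds into $\fl$, the fraction field $\mathbb F$ of $\cO$ is finite over $\C(w)$. From $x(f)y=[x,fy]-f[x,y]$ we see that $\fl$ acts on $\cO$ by derivations. The action is faithful, so $\fl\subseteq\Der\mathbb F$, and $\mathbb F$ is generated by the ratios.

Since $\fl$ is finitely generated, its elements have poles only in a finite subset of the smooth projective curve of $\mathbb F$. The same then holds for $\cO$. Choose $f\in\cO$ which has a pole wherever some element of $\cO$ has one, and let $X$ be the complement of the poles of $f$. Then $\C[f]\subseteq\cO\subseteq\C[X]$, and $\C[X]$ is a finite $\C[f]$-module. So $\cO$ is finitely generated and has finite codimension in its normalization $\C[X]$. By Seidenberg's theorem \cite{Sei} derivations of $\cO$ preserve the normalization. Thus $\fl$ is a non-zero $\cO$-submodule of $\Vect(X)$, and it has finite codimension.

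Let $\fl$ be simple. Then it has no common zero on $X$, since the fields vanishing there to high order would form a non-zero proper ideal. The conductor of $\cO$ in $\C[X]$ is a non-zero $\fl$-stable ideal, so it has no zero either. Hence $\cO=\C[X]$ and $\fl=\Vect(X)$.
\end{proof}

\begin{proposition}\label{P:current}
Let $\widehat\fs$ be a completed loop algebra and $\mathbb K=\C((t))$. Let $\fl\subseteq\widehat\fs$ be an infinite dimensional, finitely generated subalgebra of linear growth with $\mathbb K\fl=\widehat\fs$. Then $\fl$ is of current type, and it is not simple.
\end{proposition}

\begin{proof}
Let $\cR\subseteq\End_{\mathbb K}\widehat\fs$ be the unital $\C$-algebra generated by $\ad\fl$. It is finitely generated. As $\mathbb K\cR=\End_{\mathbb K}\widehat\fs$, it is prime and its centre $\cO$ lies in $\mathbb K$. Evaluation on a $\mathbb K$-basis contained in $\fl$ shows that $\cR$ has linear growth. It is infinite dimensional, because $\fl$ is a finitely generated $\cR$-module. By the theorem of Small and Warfield \cite{SW}, a finitely generated prime algebra of Gelfand-Kirillov dimension one is a finite module over its centre, and the centre is a finitely generated domain of dimension one. Hence $\fl$ is a finite torsion-free $\cO$-module. In particular, $f\fl$ is a non-zero proper ideal for every non-zero non-unit $f\in\cO$.

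Let $\mathbb F$ be the fraction field of $\cO$. The multiplication algebra $\mathbb F\cR$ of the finite-dimensional Lie algebra $\mathbb F\fl$ is central simple over $\mathbb F$. So $\mathbb F\fl$ is a direct sum of minimal ideals which are isomorphic as modules. Distinct minimal ideals commute, hence there is only one. Thus $\mathbb F\fl$ is central simple, i.e. it is an $\mathbb F$-form of a simple complex Lie algebra $\g$.

Over the function field of a complex curve every such form is quasi-split, by the theorems of Tsen and Steinberg \cite{St}. This means $\mathbb F\fl\cong(\g\otimes\mathbb F')^\Gamma$, for a Galois extension $\mathbb F'/\mathbb F$ whose group $\Gamma$ is a group of diagram automorphisms. Let $\C[X]$ be the integral closure of $\cO$ in $\mathbb F'$. Both $\fl$ and $(\g\otimes\C[X])^\Gamma$ are finite $\cO$-modules which span $\mathbb F\fl$. So they are commensurable.
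\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Let $\fl$ be the image of $L$ in the algebra of continuous derivations of $\Jb$. It is finitely generated and of linear growth. For $0\ne a\in\Jb$ the closure of $\fl a$ contains $[\Jb,a]$, since the image of $L$ is dense in $\Lh$. By Theorem \ref{T:local}, $\fl$ is therefore infinite dimensional.

If $\Jb\cong\C((z))\ddz$ then all continuous derivations are inner, and Proposition \ref{P:vect} applies.

Let $\Jb=\widehat\fs$ be a completed loop algebra. A continuous derivation of $\widehat\fs$ induces one of its centroid $\mathbb K$. This gives a homomorphism $\psi:L\to\C((t))\frac d{dt}$. If its image is infinite dimensional, we apply Proposition \ref{P:vect} to this image. Otherwise the $\psi(L_{\ge n})$ form a decreasing sequence of finite-dimensional spaces. By continuity it tends to zero. So $\psi(L_{\ge n})=0$ for large $n$, and $\psi=0$ by Lemma \ref{L:polar}(b). Then $\fl$ consists of $\mathbb K$-linear derivations, and these are inner. Thus $\fl$ is a dense subalgebra of $\widehat\fs$, and Proposition \ref{P:current} applies. \qed

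\subsection{Proof of Theorem \ref{T:simple}}
One direction is Proposition \ref{P:examples}(a). Let $L$ be simple, infinite dimensional and of finite type. If the almost-grading is polar, the preceding proof shows that $L$ satisfies the hypotheses of Proposition \ref{P:vect} or of Proposition \ref{P:current}. The latter is excluded by simplicity. So $L\cong\Vect(X)$.

If it is not polar, then $L$ has a maximal subalgebra $P$ of finite codimension. The filtration defined by $P$ and $V=L$ has zero intersection, and the completion is an infinite dimensional primitive linearly compact Lie algebra. By Cartan's theorem, see \cite{Gui2}, such an algebra consists of all formal vector fields in $m$ variables, or of those which preserve a volume form or a symplectic form (exactly or up to a constant factor), or a contact structure. For its standard filtration the associated graded algebra is finitely generated and grows like $k^m$. As $L$ is dense, generators can be lifted to $L$. Linear growth forces $m=1$. So $L\subseteq\C[[z]]\ddz$, and again $L\cong\Vect(X)$ by Proposition \ref{P:vect}.

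It remains to find the splitting. If $\dim L_+<\infty$ set $O=\emptyset$. Otherwise Proposition \ref{P:vect} applies to $L_+$ and gives a curve $X_+$ with function field $\mathbb F_+\subseteq\C(X)$. Fix $0\ne\partial\in L_+$ and let $f\partial\in L$. For large $n$ and $g\partial\in L_{\ge n}$ we have $[f\partial,g\partial]\in L_+$, so
\[
f\,\partial(g)-g\,\partial(f)\in\mathbb F_+ .
\]
Two linearly independent $g$ give a non-singular linear system over $\mathbb F_+$ for $f$ and $\partial(f)$. Hence $f\in\mathbb F_+$, and $\mathbb F_+=\C(X)$. So $X_+$ is the complement of a set $O$ of punctures in the compactification of $X$. In the same way $L_-$ defines a set $I$. The sets are disjoint since $L_+\cap L_-=0$. They cover all punctures since $L_++L_-$ has finite codimension. \qed

\section{Moduli and deformations}\label{S:moduli}

The Lie algebra $\Vect(X)$ determines the curve $X$ \cite{Gra,Sie}. Let $\mathcal M_{g,N}$ be the set of isomorphy classes of compact Riemann surfaces of genus $g$ with $N$ marked points. Theorem \ref{T:simple} gives the following.

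\begin{corollary}\label{C:moduli}
The map $X\mapsto\Vect(X)$ is a bijection from $\bigsqcup_{g\ge0,\,N\ge1}\mathcal M_{g,N}/S_N$ onto the set of isomorphy classes of infinite dimensional simple Lie algebras which admit an almost-grading of finite type.
\end{corollary}

A global deformation in the sense of \cite{FS2} is a family of Lie brackets on a fixed vector space whose structure constants are regular functions on the base. Our theorems apply to each fibre separately. They need no assumption on the base, on the special fibre, or on the leading terms of the bracket.

\begin{corollary}\label{C:deform}
Let $L$ be a fibre of a global deformation of an infinite dimensional Lie algebra, and let $L$ carry an almost-grading of finite type. If $L$ is simple, it is the vector field algebra of a unique smooth affine curve. If $L$ is polar and just infinite, it is of vector field type or of current type.
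\end{corollary}

\begin{example}
The family of \cite{FS2} consists of the algebras $\g\otimes\mathcal A$, where $\mathcal A$ is the coordinate algebra of a punctured plane cubic. In the basis used there $A_{2k}A_m=A_{2k+m}$. So for simple $\g$ every fibre is polar, just infinite and of finite type. Over a nodal cubic whose node is not a puncture, $\mathcal A$ is a singular subalgebra of codimension one in $\C[z^{-1},z]$. Thus the finite-dimensional modifications allowed in Definition \ref{D:types} do occur. They appear at the boundary of the moduli space of curves.
\end{example}

\begin{remark}
Corollary \ref{C:moduli} is a statement about isomorphy classes. We do not claim an equivalence of moduli functors. Two further questions remain open. In Theorem \ref{T:mathieu} no finite generation is assumed, whereas we use it throughout Sections \ref{S:unip} and \ref{S:point}, and we do not know whether it can be dropped from Theorem \ref{T:simple}. We also do not know the analogue of Theorem \ref{T:simple} for polynomial growth of higher degree, where the algebras of Cartan type have to be included.
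\end{remark}

\appendix
\section{Two facts on loop algebras}\label{S:app}

Let $\fs$ be the loop algebra of type $X_N^{(r)}$. Let $e_i,f_i,h_i$, $0\le i\le l$, be its Chevalley generators, $\alpha_i$ the simple roots and $\delta$ the basic imaginary root. The $h_i$ span the $l$-dimensional Cartan subalgebra $\h$, and any $l$ of them form a basis. The generator $t$ of the centroid shifts roots by $r\delta$. We fix a grading with $\deg e_i=-\deg f_i\ge0$ and $\deg t>0$.

\begin{proposition}\label{P:trivial}
Let $M=\bigoplus_{n\le0}M_n$ be a graded $\fs$-module with $\sum_{n\ge-k}\dim M_n=O(k)$. Then $\fs$ acts trivially on $M$.
\end{proposition}

\begin{proof}
Assume the contrary. As $\fs$ is perfect, we may divide by the invariants and assume that $M\ne0$ has no invariants. The top component contains a weight vector $v\ne0$ which is annihilated by all $e_i$. If its weight is zero, we replace it by a non-zero vector $f_iv$, which is again annihilated by all $e_j$. So we may assume $h_iv=cv$ with $c\ne0$ for some $i$.

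Write $e(n),f(n),h(n)$ for $t^ne_i,t^nf_i,t^nh_i$. The $h(n)$ commute, and $e(n)v=h(n)v=0$ for $n\ge1$. For $1\le k,n<m/2$ we get
\begin{multline*}
e(k)f(-n)f(n-m)v\\
=\big(-2f(k-m)+f(n-m)h(k-n)+f(-n)h(k+n-m)\big)v,
\end{multline*}
and from this
\[
e(m-k)\,e(k)\,f(-n)\,f(n-m)\,v=(c^2\delta_{kn}-2c)\,v .
\]
This matrix has corank at most one. So the vectors $f(-n)f(n-m)v$ span a space of dimension at least $m/2-2$. They all have degree $\deg v+2\deg f_i-m\deg t$. Summing over $m$ gives quadratic growth, a contradiction.
\end{proof}

For untwisted $\fs$ and $G=\fs$ the next statement is contained in the rigidity theorem of Lecomte and Roger \cite{LR}.

\begin{proposition}\label{P:H2}
Let $G$ be a graded Lie algebra with $\fs\subseteq G\subseteq\Der\fs$. Then every homogeneous two-cocycle of $\fs$ with values in $G$ is a coboundary.
\end{proposition}

\begin{proof}
A cocycle of degree $m$ defines a graded extension $\widetilde\fs$ of $\fs$ by an abelian ideal $U$, where $U_n=G_{n+m}$. We have to split it. The module $U$ has no invariants, and $G/\fs$ is a trivial module. Let $U^0$ be the space of vectors of degree zero and $\h$-weight zero in $U$. All lifts below are graded homomorphisms, and conjugation means the action of $\exp\ad u$ for $u\in U_0$.

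\smallskip
{\bf 1.} For a proper subset $\Sigma\subset\{0,\dots,l\}$ let $\g_\Sigma$ be the subalgebra generated by $\h$ and the $e_j,f_j$, $j\in\Sigma$. It is finite-dimensional and acts locally finitely on $U$. If $|\Sigma|=l$ it is semi-simple. By Whitehead's lemma it then has a lift, and the resulting lift of $\h$ acts semi-simply on $\widetilde\fs$. Two lifts of $\h$ obtained in this way differ, after a conjugation, by a map $c:\h\to U^0$. Then they commute. So $\ad c(h)$ is semi-simple and has square zero. Thus $c(h)$ is invariant, and $c=0$.

We fix one such lift of $\h$, and call a lift of $\g_\Sigma$ \emph{normalized} if it extends this one. We have seen that normalized lifts exist for every proper $\Sigma$. The group $U^0$ acts on them by conjugation.

\smallskip
{\bf 2.} By Whitehead's lemma for $sl(2)$, the group $U^0$ acts transitively on the normalized lifts of $\g_{\{j\}}$. The stabilizer is $U^0_j=\{u\in U^0\mid e_ju=0\}$. It has codimension at most one, since real root spaces are one-dimensional.

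\smallskip
{\bf 3.} Let $l\ge2$. Collect the indices $j$ with $U^0_j\ne U^0$ into classes, according to the hyperplane $U^0_j$. We claim that every class is a proper subset. Let $\alpha_j$ be a simple root of maximal length. If $U^0_j=U^0$ then $j$ lies in no class. Otherwise $\alpha_j+k\delta$ is a root, where $k\deg\delta=m$. This implies that $r$ divides $k$ \cite[Prop.~6.3]{Kac2}. Hence $U^0$ contains $t^{k/r}\h$. On this subspace the $U^0_i$ cut out the kernels of the $\alpha_i|_\h$, and for $l\ge2$ these are not all equal. This proves the claim.

For every class $\Sigma$ choose a normalized lift of $\g_\Sigma$. For the remaining indices take the unique normalized lift. This defines lifts of all $e_j$ and $f_j$. For any two indices $i\ne j$ these lifts extend to a normalized lift of $\g_{\{i,j\}}$. This is clear if $i$ and $j$ lie in the same class. Otherwise the map $U^0\to U^0/U^0_i\oplus U^0/U^0_j$ is onto, so any normalized lift of $\g_{\{i,j\}}$ can be conjugated into the required one.

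By the theorem of Gabber and Kac \cite[Thm.~9.11]{Kac2}, $\fs$ is defined by the Chevalley-Serre relations and the linear relation among the $h_i$. Each Chevalley-Serre relation involves at most two indices. Hence the lifts define a splitting.

\smallskip
{\bf 4.} Let $l=1$, and choose any normalized lifts of $\g_{\{0\}}$ and $\g_{\{1\}}$. It remains to check $[e_0,f_1]=[e_1,f_0]=0$ and the Serre relations. For $A_1^{(1)}$ the weights of $\h$ on $\widetilde\fs$ are $0,\pm\alpha$, and these relations have weight $\pm2\alpha$. For $A_2^{(2)}$ the weights are $0,\pm\alpha,\pm2\alpha$, and the relations have weight $\pm3\alpha$. So they hold automatically.
\end{proof}

\end{document}
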